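\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\reg}{reg}

\begin{document}

\title{Carries, Syzygies and the Eulerian Polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Holte's carries matrix governs the Hilbert series of the Veronese
subalgebras of a graded algebra. We show that its stationary distribution
also gives their Betti numbers to leading order, for every standard graded
algebra in every dimension. At each point of the Betti table one row
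dominates, and the dominant row changes at the zeros of an Eulerian
polynomial. This proves the Gaussian law conjectured by Ein, Erman and
Lazarsfeld for the middle row of every smooth variety of odd dimension.
\end{abstract}

\section{Introduction}\label{sec1}

Diaconis and Fulman \cite{DF} observed that Holte's transition matrix for
carries \cite{Holte} reappears in the work of Brenti and Welker \cite{BW}
on graded algebras. They suggested that limit theorems for carries might
have something to say about the algebra. This paper proves such a limit
theorem for the whole free resolution.

Add two base $4$ digits to an incoming carry of $3$. Among the sixteen
cases, the outgoing carry is $0,1,2$ in $1,12,3$ cases. Now take the algebra
generated by the fifteen monomials of degree $4$ in three variables. Its
Hilbert series is $(1+12x+3x^2)/(1-x)^3$. Its Betti numbers $k_{p,q}$
(defined in Section~\ref{sec2}) are $k_{0,0}=1$ and
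{\small
\begin{equation*}
\begin{array}{c|cccccccccccc}
p&1&2&3&4&5&6&7&8&9&10&11&12\\ \hline
q=1&75&536&1947&4488&7095&7920&6237&3344&1089&120&\cdot&\cdot\\
q=2&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot&55&24&3
\end{array}
\end{equation*}}%
The Hilbert series determines the alternating sum along each diagonal
$p+q=m$. Here no diagonal has two nonzero entries, so the whole table can be
read off from the carries. For instance $75=12\cdot12-\binom{12}{2}-3$.

In general, let $R=\bigoplus_jR_j$ be a standard graded algebra of Krull
dimension $n+1$ over a field $\kk$, with $n\ge1$. Its $d$th Veronese
subalgebra is $R^{(d)}=\bigoplus_qR_{qd}$. Put $N=\dim R_d$ and write the
Hilbert series of $R^{(d)}$ as $h^{(d)}(x)/(1-x)^{n+1}$. The following is
known.
\begin{description}
\item[(V1)] If $h^{(1)}$ has degree at most $n+1$, then $h^{(d)}$ is obtained
from it by an $(n+2)\times(n+2)$ matrix \cite{BW}. Without its border, this
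is $d^n$ times the transpose of the carries matrix for adding $n$ numbers in
base $d$ \cite{DF}.

\item[(V2)] For every $R$, as $d\to\infty$,
\begin{equation*}
\frac{h^{(d)}(x)}{N}\longrightarrow\sum_{j=0}^{n-1}A(n,j)\,x^{j+1}.
\end{equation*}
Here the Eulerian number $A(n,j)$ counts permutations of $n$ letters with
$j$ descents, and $A(n,j)/n!$ is the stationary distribution of the carries
chain. See \cite{BW,Holte}.

\item[(V3)] The example above is misleading for large $d$. Ein and
Lazarsfeld \cite{EL} proved that, for a smooth projective variety of
dimension $n$, each of the rows $q=1,\dots,n$ is nonzero for all but
$O(d^{n-1})$ of the roughly $N$ values of $p$. So almost every diagonal has
$n$ nonzero entries. They asked how large the entries are.

\item[(V4)] Ein, Erman and Lazarsfeld \cite{EEL} conjectured that each of
these rows, suitably normalized, tends to $e^{-a^2/2}$ at
$p=N/2+a\sqrt N/2$. They proved this for curves and for a model of random
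Betti tables.
\end{description}
Related Gaussian laws are known for random flag complexes \cite{EY} and for
some embeddings of Hirzebruch surfaces in which only one degree grows
\cite{Bruce}. Tables for the projective plane and small $d$ are computed in
\cite{BEGY}. To my knowledge, the asymptotic size of the Betti numbers in
\textbf{(V3)} has not been determined for any variety of dimension two or
more.

We show that the cancellation allowed by \textbf{(V3)} is of lower order, so
that \textbf{(V2)} determines the leading term of the entire table. The
theorem is stated in Section~\ref{sec2}. Section~\ref{sec3} treats products
of projective lines by an induction that follows the recurrence for Eulerian
numbers. Section~\ref{sec4} passes to arbitrary algebras and varieties, and
proves \textbf{(V4)} for the middle row in odd dimension. The last section
discusses pure tables, the parity of a carry, and the part of \textbf{(V4)}
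that remains open.

\section{Counting Syzygies}\label{sec2}

Let $V$ be a vector space of dimension $N$ and $M$ a graded $\Sym V$-module.
The Koszul group $K_{p,q}(M;V)$ is the homology of
\begin{equation}\label{koszul}
\Lambda^{p+1}V\otimes M_{q-1}\longrightarrow\Lambda^pV\otimes M_q
\longrightarrow\Lambda^{p-1}V\otimes M_{q+1}.
\end{equation}
Its dimension $k_{p,q}$ is the number of minimal $p$th syzygies of $M$ of
degree $p+q$; see \cite{Eis,Green}. For $M=R^{(d)}$ we take $V=R_d$. Betti
numbers do not change under field extension, so we assume that $\kk$ is
algebraically closed. The characteristic is arbitrary. Put
\begin{equation*}
\bar k_{p,q}=k_{p,q}\Big/\binom Np .
\end{equation*}

The answer involves the Eulerian polynomial in the form
\begin{equation*}
E_n(\nu)=\sum_{j=0}^{n-1}(-1)^jA(n,j)\,\nu^j(1-\nu)^{n-1-j}.
\end{equation*}
Thus $E_1=1$, $E_2=1-2\nu$ and $E_3=1-6\nu+6\nu^2$. The recurrence
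$A(n+1,j)=(j+1)A(n,j)+(n+1-j)A(n,j-1)$ is equivalent to
\begin{equation}\label{rec}
E_{n+1}=\frac{d}{d\nu}\big[\nu(1-\nu)E_n\big].
\end{equation}
By Rolle's theorem and induction, $E_n$ has degree $n-1$ and simple zeros
\begin{equation*}
0<\nu_1<\dots<\nu_{n-1}<1,
\end{equation*}
none of which is a zero of $E_{n+1}$. The zeros are symmetric about $1/2$.
Put $\nu_0=0$ and $\nu_n=1$. Say that row $q$ is \emph{dominant at $\nu$} if
$1\le q\le n$ and $\nu_{q-1}<\nu<\nu_q$. For surfaces the dominant row
changes at $1/2$. For threefolds it changes at $(3\mp\sqrt3)/6$, or about
$0.211$ and $0.789$.

Two published results of Eisenbud and Schreyer \cite{ES} are used. Both hold
over any field.
\begin{description}
\item[(ES1)] For any $r$ distinct integers $z_1,\dots,z_r$ there is a nonzero
vector bundle $\cE$ on $\PP^r$ such that each twist $\cE(t)$ has at most one
nonzero cohomology group, and $\chi(\cE(t))$ is a constant multiple of
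$\prod_i(t-z_i)$.

\item[(ES2)] The Betti table of a graded module of finite length over a
polynomial ring in $c$ variables is a nonnegative combination of pure
tables, with coefficients adding up to the length. The pure table with
degrees $m_0<\dots<m_c$ has the entry $c!/\prod_{l\ne p}|m_l-m_p|$ in position
$(p,q)=(p,m_p-p)$, and zeros elsewhere.
\end{description}

Here is the main result.

\begin{theorem}\label{main}
Let $R$ be a standard graded algebra of Krull dimension $n+1\ge2$, and let
$k_{p,q}$ be the Betti numbers of $R^{(d)}$. Fix $q$ and let $d\to\infty$
with $p/N\to\nu\in(0,1)$. Then
\begin{equation*}
\frac{k_{p,q}}{N\binom Np}\longrightarrow
\begin{cases}
\nu^{1-q}(1-\nu)^{q+1}\,|E_n(\nu)|&\text{if row $q$ is dominant at $\nu$},\\
0&\text{otherwise}.
\end{cases}
\end{equation*}
\end{theorem}

\section{Inductive Methods}\label{sec3}

We begin with notation. A \emph{box} of dimension $n$ with sides
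$d_1,\dots,d_n\ge1$ is the algebra $B$ for which $B_q$ is spanned by the
monomials $x^u$ with $0\le u_i\le qd_i$. It is the coordinate ring of a
product of $n$ projective lines. In this section $V=B_1$ and
$N=\prod_i(d_i+1)$. Collect the Koszul groups along diagonals:
\begin{equation*}
T_m=\bigoplus_{p+q=m}K_{p,q}(B;V),\qquad T=\bigoplus_mT_m,\qquad
\theta_m=\frac{\dim T_m}{N\binom{N-1}{m}}.
\end{equation*}
Note that $T_1=0$. The goal of the section is to prove that suitable boxes
have few syzygies on the diagonals singled out by the zeros of $E_n$.

\begin{theorem}\label{box}
For each $n\ge1$ there is a sequence of boxes of dimension $n$, with all
sides tending to infinity, and for each box there are integers
$a_1,\dots,a_{n-1}$, such that
\begin{equation*}
a_j/N\to\nu_j\qquad\text{and}\qquad\theta_{a_j}\to0\qquad(1\le j\le n-1).
\end{equation*}
\end{theorem}

The proof adds one projective line at a time. The syzygies of the larger box
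are the cohomology of a vector bundle on that line, and we must show that the
bundle has no large subbundle of too high a degree. Reducing to a product
with a projective line is also the starting point of Park's work on the
vanishing of syzygies \cite{Park}.

A box is a normal toric ring, so it is Cohen--Macaulay \cite{BH}. Dividing by
$n+1$ general linear forms gives an algebra $\bar B$ of length
$n!\prod_id_i\le n!N$ that vanishes above degree $n$. It is a module over
$\Sym U$, where $U$ is a quotient of $V$ of dimension $c=N-n-1$. Its Koszul
homology is again $T$, compatibly with contraction by $U^*\subset V^*$. Since
$\binom{c}{m-q}\le\binom{N-1}{m}$ for $0\le q\le n$, we obtain
\begin{equation}\label{bounded}
\theta_m\le n!\quad(0\le m\le N-1),\qquad T_m=0\quad(m\ge N).
\end{equation}

Contraction by an element of $V^*$ anticommutes with the Koszul differential,
so it maps $T_{m+1}$ to $T_m$. If $W$ is a vector space, call a graded
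subspace of $T\otimes W$, or of $\Lambda V\otimes W$, \emph{closed} if it is
preserved by all contractions. The first lemma is the local
Lubell--Yamamoto--Meshalkin inequality.

\begin{lemma}\label{lym}
If $\dim V=J$ and $Y\subset\Lambda V\otimes W$ is closed, then
$\dim Y_j/\binom Jj$ is nonincreasing in $j$.
\end{lemma}

\begin{proof}
Order the basis elements $e_I\otimes w_l$ first by $l$ and then
lexicographically by the set $I$. The number of leading terms of $Y_j$ is
$\dim Y_j$. If $e_I\otimes w_l$ is the leading term of $y$ and $a\in I$, then
$e_{I\setminus a}\otimes w_l$ is the leading term of the contraction of $y$
with $e_a^*$. Counting pairs $(I,a)$ gives
$(j+1)\dim Y_{j+1}\le(J-j)\dim Y_j$.
\end{proof}

The next lemma is an analogue for $T$. Its error term involves only $n$
diagonals, which we are free to choose. The device of pairing a resolution
with a bundle from \textbf{(ES1)} is due to Eisenbud and Schreyer \cite{ES};
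see also \cite{EE}.

\begin{lemma}\label{key}
Let $B$ be a box with $c\ge2$. Let $A$ be a set of $n$ integers in $[0,N-1]$,
and let $i,i+1\in[0,N-1]\setminus A$. Put
\begin{equation*}
\pi(x)=\prod_{a\in A}|x-a|,\qquad
\epsilon_i=\sum_{a\in A}\frac{\theta_a}
{|a-i|\,|a-i-1|\prod_{a'\in A\setminus a}|a-a'|}.
\end{equation*}
Let $Y\subset T\otimes W$ be closed, and put
$\phi_m=\dim Y_m\big/\big(N\binom{N-1}m\dim W\big)$. Then
\begin{equation*}
\frac{\phi_{i+1}}{\pi(i+1)}\le\frac{\phi_i}{\pi(i)}+\epsilon_i,
\qquad
\left|\frac{\theta_{i+1}}{\pi(i+1)}-\frac{\theta_i}{\pi(i)}\right|
\le\epsilon_i.
\end{equation*}
\end{lemma}

\begin{proof}
Let $A^+=A\cup\{i,i+1\}$. Exactly $c-1$ integers $x\in[0,N-1]$ lie outside
$A^+$. Use \textbf{(ES1)} to choose $\cE$ on $\PP^{c-1}$ such that $\cE(-x)$
has no cohomology for these $x$. For $x\in A^+$, the total dimension of
$H^*(\cE(-x))$ is then
\begin{equation}\label{weights}
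\eta_x=\frac{C}{\binom{N-1}{x}\prod_{y\in A^+\setminus x}|x-y|},
\end{equation}
with $C>0$ independent of $x$.

Let $y_1,\dots,y_c$ be a basis of $U$, and let $\iota_1,\dots,\iota_c$ be the
dual contractions. Give $\Sym U\otimes\Lambda U\otimes\bar B$ the differential
$\partial-\sum_ly_l\otimes\iota_l$, where $\partial$ is the Koszul
differential of $\bar B$. This is the standard free resolution of $\bar B$.
Since $\bar B$ has finite length, the corresponding complex of vector bundles
on $\PP^{c-1}$ is exact. Tensor it with $\cE$ and filter by the total degree
$m$ of $\Lambda U\otimes\bar B$. The map $\partial$ preserves $m$ and the
other summand lowers it by one. We get a spectral sequence converging to
zero, whose first page is
\begin{equation*}
\bigoplus_{m\in A^+}T_m\otimes H^*(\cE(-m)).
\end{equation*}
Its $r$th differential lowers $m$ by $r$. Consider the component
\begin{equation*}
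\Phi=\sum_l\iota_l\otimes y_l:\;
T_{i+1}\otimes H^*(\cE(-i-1))\longrightarrow T_i\otimes H^*(\cE(-i))
\end{equation*}
of the first differential, up to sign. No other differential connects the
degrees $i+1$ and $i$. Hence the kernel and the cokernel of $\Phi$ can only
be cancelled by terms with $m\in A$. Each therefore has dimension at most
$\sum_{a\in A}\eta_a\dim T_a$.

Since $Y$ is closed, $\Phi\otimes1_W$ maps $Y_{i+1}\otimes H^*(\cE(-i-1))$
into $Y_i\otimes H^*(\cE(-i))$. It follows that
\begin{equation*}
\eta_{i+1}\dim Y_{i+1}\le\eta_i\dim Y_i+\dim W\sum_{a\in A}\eta_a\dim T_a.
\end{equation*}
Substituting \eqref{weights} gives the first inequality. The second follows
in the same way from the bounds on the kernel and cokernel of $\Phi$.
\end{proof}

Now let $B'$ be the box with sides $d_1,\dots,d_n,D$. Thus
$B'_q=B_q\otimes H^0(\PP^1,\cO(qD))$. Primes will refer to $B'$, so that
$N'=N(D+1)$. Put $\mu(i,m)=i(D+1)-m$.

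\begin{lemma}\label{bundle}
There are subspaces $Y_{i,j}\subset T_i\otimes\Lambda^j\kk^{ND}$ with the
following properties. For fixed $j$, the sum $\bigoplus_iY_{i,j}$ is closed
under contraction by $V^*$. For fixed $i$, the sum $\bigoplus_jY_{i,j}$ is
closed under contraction by $(\kk^{ND})^*$. For every $m$,
\begin{equation}\label{h0h1}
\dim T'_m\le2\sum_i\big(\mu(i,m)+1\big)\dim Y_{i,m-i}
-\sum_i\big(\mu(i,m)+1\big)\binom{ND}{m-i}\dim T_i.
\end{equation}
\end{lemma}

\begin{proof}
On $\PP^1$, form the Koszul complex with terms
$\Lambda^{m-q}V'\otimes B_q\otimes\cO(qD)$, for $0\le q\le m$. These terms
have no $H^1$, and their global sections form the complex that computes
$T'_m$. Let $\cH_m$ be the direct sum of the homology sheaves. On a curve the
hypercohomology spectral sequence degenerates, so
\begin{equation}\label{euler}
\dim T'_m=h^0(\cH_m)+h^1(\cH_m)=2h^0(\cH_m)-\chi(\cH_m).
\end{equation}

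Evaluation gives an exact sequence
\begin{equation*}
0\to\cW\to V'\otimes\cO\to V\otimes\cO(D)\to0,\qquad
\cW\cong\cO(-1)^{\oplus ND}.
\end{equation*}
It splits locally, and $\cW$ acts by zero. So locally our complex is
$\Lambda\cW$ tensored with the Koszul complex of $B$. Hence $\cH_m$ is a
vector bundle. Filtering by the number of factors from $\cW$ gives subbundles
with successive quotients
\begin{equation}\label{graded}
T_i\otimes\Lambda^{m-i}\cW\otimes\cO(iD),\qquad 0\le i\le N-1.
\end{equation}
The $i$th quotient is a direct sum of copies of $\cO(\mu(i,m))$. Therefore
$\chi(\cH_m)$ is the second sum in \eqref{h0h1}.

Split $\cH_m$ into line bundles, and let $\cG_m$ be the sum of those of
nonnegative degree. This is the subsheaf generated by the global sections,
and $h^0(\cH_m)=\deg\cG_m+\rank\cG_m$. The filtration induces one on $\cG_m$,
whose quotients are subsheaves of the bundles \eqref{graded}. Fix a general
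point $x\in\PP^1$ and let $Y_{i,m-i}$ be the fiber at $x$ of the $i$th
quotient. A subsheaf of rank $r$ in a sum of copies of $\cO(\mu)$ has degree
at most $r\mu$. So $h^0(\cH_m)$ is at most the first sum in \eqref{h0h1}, and
\eqref{euler} gives the inequality.

It remains to check closure. Contraction by an element of $(V')^*$ defines a
map of sheaves $\cH_m\to\cH_{m-1}$. It preserves global sections, so it sends
$\cG_m$ into $\cG_{m-1}$. Choose a splitting $V'=V\oplus\cW_x$. It identifies
the fiber of $\bigoplus_m\cH_m$ at $x$ with $T\otimes\Lambda\cW_x$. The space
$Y_{i,j}$ consists of the components of $T$-degree $i$ of those vectors in the
fiber of $\cG_{i+j}$ that have no component of higher $T$-degree. Contraction
by $V^*$ lowers the $T$-degree by exactly one, and contraction by $\cW_x^*$
preserves it. So both preserve $\bigoplus Y_{i,j}$.
\end{proof}

The sums in \eqref{h0h1} are hypergeometric averages, and they can be summed
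by parts.

\begin{lemma}\label{parts}
Let $i$ be random with law
$w_i=\binom{N-1}{i}\binom{ND}{m-i}\big/\binom{N'-1}{m}$. For every function
$f$,
\begin{equation*}
N\,\EE\big[\mu(i,m)f(i)\big]
=\EE\Big[(m-i)\Big((N-1-i)\big(f(i+1)-f(i)\big)-f(i)\Big)\Big].
\end{equation*}
\end{lemma}

\begin{proof}
We have $(i+1)(ND-m+i+1)\,w_{i+1}=(N-1-i)(m-i)\,w_i$. Hence
\begin{equation*}
\EE\big[i(ND-m+i)f(i)\big]=\EE\big[(N-1-i)(m-i)f(i+1)\big].
\end{equation*}
Now use the identity $i(ND-m+i)=(N-1-i)(m-i)+N\mu(i,m)+(m-i)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{box}.]
For $n=1$ there is nothing to prove. Suppose that the theorem holds for $n$.
Let $B$ run through the corresponding sequence of boxes, and put
$A=\{1,a_1,\dots,a_{n-1}\}$. Then $\theta_a\to0$ for every $a\in A$. Below,
$o(1)$ denotes a quantity that tends to zero along the sequence, uniformly in
the other variables. We take $D\ge N^6$.

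Fix a zero $\xi$ of $E_{n+1}$, and put $\Pi(\nu)=\nu E_n(\nu)$. The zeros of
$\Pi$ are $\nu_0,\dots,\nu_{n-1}$, so $\Pi(\xi)\ne0$. By \eqref{rec},
\begin{equation}\label{crit}
(1-\xi)\,\frac{\Pi'(\xi)}{\Pi(\xi)}=1.
\end{equation}
Call $i$ \emph{central} if $|i-\xi N|\le N^{2/3}$. For central $i$, the
quantities in Lemma \ref{key} satisfy
\begin{equation}\label{pi}
(N-1-i)\Big(\frac{\pi(i+1)}{\pi(i)}-1\Big)=1+o(1),\qquad
N\,\pi(i+1)\,\epsilon_i=o(1).
\end{equation}
The first statement follows from \eqref{crit}. For the second, $\pi(i+1)$ has
order $N^n$, while each denominator in $\epsilon_i$ has order $N^{n+1}$.

Take the spaces of Lemma \ref{bundle} and put
\begin{equation*}
\phi(i,j)=\frac{\dim Y_{i,j}}{N\binom{N-1}{i}\binom{ND}{j}},\qquad
\delta(i,j)=\phi(i,j-1)-\phi(i,j).
\end{equation*}
Then $0\le\phi(i,j)\le\theta_i\le n!$. By Lemma \ref{lym}, $\delta(i,j)\ge0$,
so $\sum_j\delta(i,j)\le n!$ for each $i$. Among the $\lceil\sqrt D\,\rceil$
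integers following $\xi N'$, we can therefore choose $m$ with
\begin{equation}\label{delta}
\sum_i\delta(i,m-i)\le n!\,N/\sqrt D=o(1/N).
\end{equation}
For this $m$, put $f(i)=\phi(i,m-i)$, and put $f(N)=\theta_N=0$. Let $i$ be
central and let $j=m-i$. Apply Lemma \ref{key} to $\bigoplus_lY_{l,j-1}$, with
$W=\Lambda^{j-1}\kk^{ND}$. By \eqref{pi},
\begin{equation*}
(N-1-i)\big(\phi(i+1,j-1)-\phi(i,j-1)\big)\le\phi(i,j-1)+o(1).
\end{equation*}
Here $\phi(i+1,j-1)=f(i+1)$ and $\phi(i,j-1)=f(i)+\delta(i,j)$. So
\eqref{delta} gives
\begin{equation}\label{upper}
(N-1-i)\big(f(i+1)-f(i)\big)-f(i)\le N\delta(i,j)+o(1)=o(1).
\end{equation}
The second inequality of Lemma \ref{key} gives, in the same way,
\begin{equation}\label{equal}
(N-1-i)(\theta_{i+1}-\theta_i)-\theta_i=o(1).
\end{equation}
For any $i$, the left sides of \eqref{upper} and \eqref{equal} are $O(N)$.
Under the law $w$, Hoeffding's inequality shows that $i$ is central except
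with probability $O(e^{-N^{1/3}})$. Since $0\le m-i\le N'$, Lemma \ref{parts}
yields
\begin{equation*}
\frac N{N'}\,\EE\big[\mu(i,m)f(i)\big]\le o(1),\qquad
\frac N{N'}\,\EE\big[\mu(i,m)\theta_i\big]=o(1).
\end{equation*}
Finally, divide \eqref{h0h1} by $N'\binom{N'-1}{m}$. The result is
\begin{equation*}
\theta'_m\le\frac N{N'}\,
\EE\Big[\big(\mu(i,m)+1\big)\big(2f(i)-\theta_i\big)\Big]
\le o(1)+\frac{2\,n!}{D+1}.
\end{equation*}
Thus $\theta'_m\to0$ and $m/N'\to\xi$. The same boxes $B'$ serve for every
zero $\xi$ of $E_{n+1}$, so the induction is complete.
\end{proof}

{\it Remark and example:} For $n=1$ the box is the coordinate ring of a
rational normal curve, and $\theta_i$ is proportional to $i-1$ for $i\ge1$.
By Lemma \ref{parts}, when $m\approx\nu N'$ the bundle $\cH_m$ has slope about
$D(1-2\nu)$. Its slope is zero at the zero of $E_2$. The quotients
\eqref{graded} typically have degrees of order $D\sqrt N$ there, of both
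signs. The proof shows that these almost entirely cancel.

\medskip

Having few syzygies on $n$ diagonals forces the shape of the whole table.

\begin{cor}\label{boxrows}
Along the sequence of Theorem \ref{box}, suppose that $p/N\to\nu\in(0,1)$ and
that row $q$ is not dominant at $\nu$. Then $\bar k_{p,q}(B)/N\to0$.
\end{cor}

\begin{proof}
Apply \textbf{(ES2)} to $\bar B$. Each pure table that occurs uses $c+1$ of the
$N$ degrees $0,\dots,N-1$. So it omits a set $\alpha$ of $n$ degrees. Its entry
of degree $m$ equals
\begin{equation*}
\frac{c!}{(N-1)!}\binom{N-1}{m}\prod_{a\in\alpha}|m-a|.
\end{equation*}
This entry lies in row $q$, where $q$ is the number of elements of $\alpha$
below $m$. For $x\in[0,1]^n$, let $g_q(\nu,x)$ be $\prod_l|\nu-x_l|$ if exactly
$q$ of the $x_l$ are less than $\nu$, and zero otherwise. This function is
continuous in $(\nu,x)$. There is therefore a measure $\rho$ on $[0,1]^n$, of
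bounded total mass and carried by the points $\alpha/N$, such that
\begin{equation}\label{mixture}
\frac{k_{m-q,q}}{N\binom{N-1}{m}}=\int g_q(m/N,x)\,\rho(dx).
\end{equation}
Pass to any subsequence along which $\rho$ converges weakly to some
$\rho_\infty$. Sum \eqref{mixture} over $q$, and use $\theta_1=0$ and
$\theta_{a_j}\to0$. This gives
\begin{equation*}
\int\prod_l|\nu_j-x_l|\,\rho_\infty(dx)=0\qquad(0\le j\le n-1).
\end{equation*}
So $\rho_\infty$ is carried by the points whose coordinates are
$\nu_0,\dots,\nu_{n-1}$ in some order. At such a point $g_q(\nu,x)=0$ unless
row $q$ is dominant at $\nu$. Take $m=p+q$ in \eqref{mixture}, and note that
$\binom{N-1}{p+q}/\binom Np$ is bounded.
\end{proof}

\section{Applications to Veronese Algebras}\label{sec4}

Upper bounds for Betti numbers pass from boxes to arbitrary algebras. The
Hilbert series then supplies the matching lower bound. We use three standard
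estimates.

\begin{lemma}\label{three}
Let $M$ and $M'$ be graded $\Sym V$-modules, with $\dim V=N$.
\begin{enumerate}
\item $\bar k_{p,q}(M;V)\le\dim M_q$.
\item Suppose that the kernel and cokernel of a map $M\to M'$ have dimension
at most $\eta$ in degrees $q-1,q,q+1$. If $p/N$ stays in a compact subset of
$(0,1)$, then $|\bar k_{p,q}(M;V)-\bar k_{p,q}(M';V)|=O(\eta)$.
\item If $U\subset V$ is a subspace, then
$\bar k_{p,q}(M;V)\le\EE\,\bar k_{i,q}(M;U)$. Here $i$ is the number of elements
that a random $p$-subset of an $N$-set shares with a fixed subset of size
$\dim U$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first part is immediate from \eqref{koszul}. The second follows from the
first and the long exact sequences of Koszul homology. For the third, filter
$\Lambda V$ by the number of factors from $U$. The associated graded complex
is $\Lambda(V/U)$ tensored with the Koszul complex for $U$. Passing to an
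associated graded complex cannot decrease homology, so
\begin{equation*}
k_{p,q}(M;V)\le\sum_i\binom{N-\dim U}{p-i}k_{i,q}(M;U).\qedhere
\end{equation*}
\end{proof}

\begin{lemma}\label{small}
Let $R$ be as in Theorem \ref{main}. Suppose that $p/N\to\nu\in(0,1)$ and that
row $q$ is not dominant at $\nu$. Then $\bar k_{p,q}(R^{(d)})=o(d^n)$.
\end{lemma}

\begin{proof}
First let $R$ be the polynomial ring $S=\kk[x_0,\dots,x_n]$. A basis of $S_{qd}$
is indexed by the lattice points $u$ of $qd\Delta$, where $\Delta$ is the
standard simplex in $\mathbb{R}^n$. Fix a box $B$ from Theorem \ref{box}, with
sides $d_1,\dots,d_n$ and with $N_B$ generators. Tile $\mathbb{R}^n$ by the grid
of translates of $\prod_l[0,d_l]$. Let $\psi(x)=\sum_l\psi_l(x_l)$, where
$\psi_l$ is convex and piecewise linear with corners exactly at the multiples
of $d_l$.

Give the monomial $u$ of degree $q\ge1$ the weight $q\,\psi(u/q)$, give $1$ the
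weight zero, and extend additively to the Koszul complex. By convexity the
differential does not increase weight. The associated graded complex is the
Koszul complex of a module $\Gamma$ with the same basis as $S^{(d)}$. In
$\Gamma$, the product of $v$ (of degree one) and $u$ (of degree $q\ge1$) is
$u+v$ if $v$ and $u/q$ lie in a common tile, and is zero otherwise. Hence
$k_{p,q}(S^{(d)})\le k_{p,q}(\Gamma)$.

For each tile $\tau\subset d\Delta$, the monomials outside the cone over $\tau$
span a submodule of $\Gamma$. The quotient $B_\tau$ is a copy of $B$, on which
the generators outside $\tau$ act by zero. Consider the map
$\Gamma\to\bigoplus_\tau B_\tau$ in a fixed degree. Its kernel comes from points
near the boundary of the simplex, and has dimension $O_B(d^{n-1})$. Its
cokernel comes from points shared by several tiles, and has dimension
$O(d^n\sum_l1/d_l)$, with a constant independent of $B$. There are at most
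$2^nd^n/N_B$ tiles. Apply parts 2 and 3 of Lemma \ref{three}, the latter with
$U$ spanned by the generators in $\tau$. As $d\to\infty$ with $B$ fixed, the
variable $i$ becomes binomial, so
\begin{equation*}
\limsup_{d\to\infty}\frac{\bar k_{p,q}(S^{(d)})}{d^n}
\le2^n\,\frac{\EE\,\bar k_{i,q}(B)}{N_B}+O\Big(\sum_l\frac1{d_l}\Big),
\qquad i\sim\mathrm{Bin}(N_B,\nu).
\end{equation*}
Now let $B$ run through the sequence of Theorem \ref{box}. The ratio
$\bar k_{i,q}(B)/N_B$ is bounded by part 1 of Lemma \ref{three}, and
$i/N_B\to\nu$ in probability. So the right side tends to zero by Corollary
\ref{boxrows}.

For general $R$, choose a Noether normalization $S\subset R$ by linear forms.
Let $e$ be the rank of $R$ over $S$. For some $a$ there is an inclusion
$S(-a)^{\oplus e}\subset R$ whose cokernel has Krull dimension at most $n$. The
inclusion $S(-a)^{\oplus e}\subset S^{\oplus e}$ given by $x_0^a$ has the same
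property. Pass to the degrees divisible by $d$. In each fixed degree both
cokernels then have dimension $O(d^{n-1})$. So part 2 of Lemma \ref{three}
gives
\begin{equation*}
\bar k_{i,q}(R^{(d)};S_d)=e\,\bar k_{i,q}(S^{(d)};S_d)+O(d^{n-1})=o(d^n)
\end{equation*}
whenever $i/\dim S_d\to\nu$. Apply part 3 with $U=S_d$. There
$i/\dim S_d\to\nu$ in probability, and part 1 bounds the contribution of the
remaining $i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}.]
The dimension $N$ has order $d^n$, so Lemma \ref{small} settles the rows that
are not dominant. Suppose that row $q$ is dominant at $\nu$, and put $m=p+q$.

For $d>\reg R$, the local cohomology of $R^{(d)}$ vanishes in positive degrees.
Hence $R^{(d)}$ has regularity at most $n+1$, and all rows beyond $n+1$ are
zero. For large $d$, the number $\dim R_{jd}$ is a polynomial in $j\ge1$, and
$\dim R_{jd}/N\to j^n$. So $h^{(d)}$ has degree at most $n+1$ and satisfies
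\textbf{(V2)}. The Euler characteristic of the Koszul complex in degree $m$ is
\begin{equation*}
\sum_{l=0}^{n+1}(-1)^lk_{m-l,l}
=\sum_{j=0}^{n+1}(-1)^jh^{(d)}_j\binom{N-n-1}{m-j}.
\end{equation*}
Divide by $N\binom{N-1}{m}$. Since
$\binom{N-n-1}{m-j}/\binom{N-1}{m}\to\nu^j(1-\nu)^{n-j}$, the right side tends
to $-\nu E_n(\nu)$. By Lemma \ref{small}, every term on the left with $l\ne q$
tends to zero. Therefore
\begin{equation*}
\frac{k_{p,q}}{N\binom{N-1}{p+q}}\longrightarrow\nu\,|E_n(\nu)|.
\end{equation*}
Finally, $\binom{N-1}{p+q}/\binom Np\to\nu^{-q}(1-\nu)^{q+1}$.
\end{proof}

The papers \cite{EL,EEL} consider somewhat more general embeddings. Let $X$ be
a smooth projective variety of dimension $n\ge1$, and let $L_d=dA+P$, with $A$
an ample divisor and $P$ any divisor. Take
$M=\bigoplus_{q\ge0}H^0(X,qL_d)$ and $V=H^0(X,L_d)$, with $N=\dim V$.

\begin{theorem}\label{variety}
The conclusion of Theorem \ref{main} holds for the Betti numbers of $(X,L_d)$.
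\end{theorem}

\begin{proof}
Choose $s$ such that $H=sA$ is very ample, and let $R$ be the homogeneous
coordinate ring of $X$ in this embedding. For a large constant $c_0$, put
$d'=\lfloor d/s\rfloor-c_0$. Then $L_d-d'H$ has a nonzero section $\sigma$.
Multiplication by $\sigma^q$ in degree $q$ embeds $R^{(d')}$ as a subalgebra of
$M$. By Riemann--Roch, it has codimension $O(d^{n-1})$ in each fixed degree. So
Lemma \ref{three}, with $U=\sigma R_{d'}$, extends Lemma \ref{small} to $M$.

For large $d$, Serre vanishing gives $H^l(X,qL_d)=0$ for all $l,q\ge1$. Hence
$M$ has regularity at most $n+1$, the number $\dim M_q$ is a polynomial in
$q\ge1$, and $\dim M_q/N\to q^n$. The rest of the proof of Theorem \ref{main}
applies unchanged.
\end{proof}

We can now prove the central limit theorem. For odd $n$, let
$t_n=|\sum_j(-1)^jA(n,j)|$. These are the tangent numbers $1,2,16,272,\dots$.

\begin{theorem}\label{clt}
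In the setting of Theorem \ref{main} or Theorem \ref{variety}, the following
hold as $d\to\infty$.
\begin{enumerate}
\item Let $n$ be odd and $q=(n+1)/2$. If $p=N/2+a\sqrt N/2+o(\sqrt N)$, then
\begin{equation*}
k_{p,q}\sim\frac{t_n}{2^{n+1}}\sqrt{\frac{2N}{\pi}}\;2^N\,e^{-a^2/2}.
\end{equation*}
\item For odd $n$, the sum of all the Betti numbers is asymptotic to
$t_nN2^{N-n-1}$, and a fraction $1-o(1)$ of this sum lies in row $(n+1)/2$.
\item For even $n$, the sum of all the Betti numbers is $o(N2^N)$.
\end{enumerate}
\end{theorem}

\begin{proof}
The $n-1$ zeros of $E_n$ are simple and symmetric about $1/2$. If $n$ is odd,
row $(n+1)/2$ is therefore dominant at $1/2$, and the limit in Theorem
\ref{main} is $|E_n(1/2)|/4=t_n/2^{n+1}$. The first part follows from the local
limit theorem for $\binom Np$. If $n$ is even, $1/2$ is a zero of $E_n$, so no
row is dominant there.

For the sums, write $\sum_pk_{p,q}=2^N\,\EE\,\bar k_{p,q}$ with
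$p\sim\mathrm{Bin}(N,1/2)$. Only rows $q\le n+1$ occur, and $\bar k_{p,q}=O(N)$
by Lemma \ref{three}. Bounded convergence completes the proof.
\end{proof}

{\it Remarks:}
\begin{enumerate}
\item The first part is \textbf{(V4)} for the middle row, with an explicit
normalization. For $n=1$ it recovers the result of \cite{EEL} for curves.

\item For every threefold, Theorem \ref{variety} gives
\begin{equation*}
k_{p,2}\sim\frac{(1-\nu)^3(6\nu-6\nu^2-1)}{\nu}\,N\binom Np
\qquad\text{for }\ \frac{3-\sqrt3}6<\nu<\frac{3+\sqrt3}6.
\end{equation*}
In this range rows $1$ and $3$ are nonzero by \textbf{(V3)}, but negligible by
comparison.

\item For every surface, $k_{p,1}\sim(1-\nu)^2(1-2\nu)N\binom Np$ when
$\nu<1/2$. When $\nu>1/2$, we have
$k_{p,2}\sim\nu^{-1}(1-\nu)^3(2\nu-1)N\binom Np$.
\end{enumerate}

\section{Three Related Topics}\label{sec5}

\subsection{Pure tables}

The random tables of \cite{EEL} are made by choosing the coefficients in
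\textbf{(ES2)} independently, so their weight is spread over many different
pure tables. Actual Veronese algebras behave differently. Take $R=S$. Then
$S^{(d)}$ is Cohen--Macaulay, with an Artinian reduction of length $d^n$ that
vanishes above degree $n$, so \eqref{mixture} applies to it. By Lemma
\ref{small} and the argument of Corollary \ref{boxrows}, all but a vanishing
fraction of the weight lies on pure tables whose omitted degrees are
\begin{equation*}
\nu_0N+o(N),\quad\nu_1N+o(N),\quad\dots,\quad\nu_{n-1}N+o(N).
\end{equation*}
In this sense the resolution is asymptotically pure, with its jumps at the
zeros of the Eulerian polynomial.

\subsection{The parity of a carry}

Let $\kappa$ have the stationary distribution of the carries chain for $n$
summands. By the main theorem of \cite{DF}, this chain is also the descent
process of a riffle shuffled deck of $n$ cards. The polynomial in Theorem
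\ref{main} is a generating function for $\kappa$:
\begin{equation*}
E_n(\nu)=n!\,(1-\nu)^{n-1}\,\EE\Big(\frac{-\nu}{1-\nu}\Big)^{\kappa}.
\end{equation*}
Let $e$ be the multiplicity of $R$, so that $n!N\sim ed^n$. The last two parts of
Theorem \ref{clt} then become a single formula, valid for every $n$:
\begin{equation*}
\frac{\sum_{p,q}k_{p,q}(R^{(d)})}{e\,d^n\,2^{N-n-1}}\longrightarrow
\big|P(\kappa\text{ is even})-P(\kappa\text{ is odd})\big|.
\end{equation*}
With two summands the carry is equally likely to be $0$ or $1$, and the limit is
zero. With three summands the carries $0,1,2$ have probabilities $1/6,2/3,1/6$,
and the limit is $1/3$.

\subsection{The smaller rows}

Theorem \ref{main} gives only an upper bound for a row that is not dominant, and
no rate of convergence is claimed. Conjecture \textbf{(V4)} allows a different
normalization for each row. It therefore remains open for the other rows in odd
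dimension, and for all rows in even dimension. Theorem \ref{clt} shows that in
each of these cases the row is $o(\sqrt N\,2^N)$ throughout the central window.
To decide its shape there, one would need the size of the error term in Theorem
\ref{main}.

\end{document}
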